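\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\GG}{\mathsf G}
\renewcommand{\i}{\mathrm i}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\rsc}{\rho_{\mathrm{sc}}}
\newcommand{\msc}{m_{\mathrm{sc}}}
\newcommand{\Sine}{\mathrm{Sine}_1}

\title[The Anderson Hamiltonian on arithmetic tori]{Quantum Chaos for the Anderson Hamiltonian on Arithmetic Tori}
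\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the high energy limit of the Laplacian with a white noise potential, of any fixed strength, on a flat two-dimensional torus. If the torus is arithmetic, for instance square, then almost surely a full density subsequence of the eigenfunctions {\em equidistributes in phase space} and converges locally to {\em Berry's random wave}, and the level spacings follow the {\em GOE law}. On a Diophantine torus, and so on almost every torus, we prove the opposite: nearly all eigenfunctions are carried by a bounded number of plane waves, and quantum ergodicity fails.
\end{abstract}

\maketitle

\section{Introduction}

The Anderson Hamiltonian, that is the Laplacian with a white noise potential, is the basic continuum model of a quantum particle in a disordered medium. In two dimensions it has to be renormalized, and it was first constructed, on the square torus, by Allez and Chouk \cite{AC}. A disordered system which is not localized is expected to behave like a chaotic one in three respects. Its eigenfunctions should be quantum ergodic, they should look locally like Berry's random wave \cite{Berry}, and its eigenvalues should be spaced like those of the Gaussian Orthogonal Ensemble (GOE), cf.\ \cite{BGS}. In one dimension the spectrum is understood in detail \cite{DL}. On surfaces one has a Weyl law \cite{Mouzard,BDM} and $L^q$ bounds for eigenfunctions \cite{MZ}, but we know of no published result that decides any of the three expectations on a flat two-dimensional torus.

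We prove all three on arithmetic tori, and disprove the first on Diophantine tori. The idea comes from the work of Kurlberg and Uebersch\"ar \cite{KU}, who, building on \cite{RU}, established quantum ergodicity for the new eigenfunctions of one point scatterer on the square torus. They discard a negligible set of Laplace eigenvalues so that each remaining one has large multiplicity and equidistributed lattice points, and they use a sieve to keep its neighbors from interfering. A point scatterer has rank one and affects a density zero part of the spectrum. White noise moves every eigenvalue, so here levels must be counted with multiplicity and the perturbation has infinite rank. The method survives because of an inequality between exponents. A typical level of size $X$ has multiplicity $N\le(\log X)^{0.85}$, and the noise splits it into a cluster of width about $\sqrt N$, while the next level is at least $(\log X)^{0.49}$ away. Each cluster is therefore governed by one $N\times N$ random matrix.

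Our negative result is the counterpart of the superscars found in \cite{KU2} for a point scatterer. For random point impurities, equidistribution in position space was studied in \cite{U}. Quantum ergodicity and Gaussian behavior were known for suitably {\em chosen} functions in large Laplace eigenspaces \cite{Zelditch,Bourgain}; in our setting the operator makes the choice. GOE behavior has recently been obtained for smoothed counting functions of randomly perturbed Anosov systems \cite{Moy}, and for the Anderson model on large random regular graphs \cite{OA}.

\subsection{Spectrum of the Anderson Hamiltonian}
Let $\LL\subset\R^2$ be a lattice. Give $\T=\R^2/2\pi\LL^*$ its Haar probability measure, and put $e_\xi(x)=e^{\i\langle\xi,x\rangle}$ for $\xi\in\LL$. White noise of strength $\sigma>0$ is the series
$$V=\sum_{k\in\LL}g_ke_k,\qquad g_{-k}=\overline{g_k},\qquad \EE|g_k|^2=\sigma^2\quad(k\ne0),$$
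where the $g_k$ are otherwise independent circular complex Gaussians. We take $g_0=0$, since this mode only shifts the spectrum. Let
$$V_\Lambda=\sum_{|k|\le\Lambda}g_ke_k,\qquad c_\Lambda=\sigma^2\sum_{0<|k|\le\Lambda}|k|^{-2},\qquad H_\Lambda=-\Delta+V_\Lambda+c_\Lambda .$$
The Anderson Hamiltonian $H$ is the norm resolvent limit of $H_\Lambda$ (see Lemma~\ref{cutoff}). Its eigenvalues, with multiplicity, are $\lambda_1\le\lambda_2\le\cdots$. By $\psi_j$ we always mean an {\em arbitrary} real, $L^2$-normalized eigenfunction with eigenvalue $\lambda_j$.

\subsection{Critical coupling}
The mean spacing of the numbers $|\xi|^2$ is constant, and so is the typical size of the matrix elements $g_{\xi-\eta}$. The noise is thus neither weak nor strong at high energy, and the outcome depends on the fine structure of the Laplace spectrum.

Let $\mathcal Q$ be the form $|\xi|^2$, written in a basis of $\LL$. We call $\T$ {\em arithmetic} if $\mathcal Q$ is a multiple of an integral form. We call it {\em Diophantine} if there is $\kappa>0$ such that $\|\mathcal Q-\mathcal Q'/t\|\ge t^{-\kappa}$ for all integral forms $\mathcal Q'$ and all real $t\ge2$. Almost every torus is Diophantine.

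On an arithmetic torus spacings are measured as follows. Suppose that the $j$-th Laplace eigenvalue has multiplicity $N$, and that $j$ is the $i$-th of the $N$ indices sharing this eigenvalue. With $\rsc(x)=\frac1{2\pi}\sqrt{4-x^2}$, define $\gamma_j$ and $\varrho_j$ by
$$\int_{-2}^{\gamma_j}\rsc=\frac{i-1/2}{N},\qquad \varrho_j=\frac{\sqrt N\,\rsc(\gamma_j)}{\sigma}.$$
Let $\Sine$ be the bulk point process of the GOE, with unit intensity. Let $\mathbf P_m$ be the law of the $m$ consecutive gaps that follow a typical point (that is, under the Palm measure). Thus $\mathbf P_1$ is the Gaudin--Mehta spacing distribution.

\subsection{Semiclassical Measures and Local Limits}
For $a\in C^\infty(\T\times S^1)$ define $\Op(a)e_\xi=a(x,\xi/|\xi|)e_\xi$ for $\xi\ne0$, and $\Op(a)e_0=0$. A sequence of eigenfunctions {\em equidistributes in phase space} if $\langle\Op(a)\psi_j,\psi_j\rangle$ tends to the mean value of $a$ for every such $a$.

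Berry's random wave is the centered stationary Gaussian field on $\R^2$ with covariance $J_0(|y|)$. Following \cite{Ing,ABL}, we compare it with the field $y\mapsto\psi_j(x+y/\sqrt{\lambda_j})$, where the noise is frozen and $x$ is uniformly distributed on $\T$.

\subsection{Main Results}

\begin{thm}\label{QE}
Let $\T$ be arithmetic and $\sigma>0$. Almost surely there is a set of indices of density one along which
\begin{enumerate}
\item[(i)] $\psi_j$ equidistributes in phase space;
\item[(ii)] $\psi_j(x+\cdot/\sqrt{\lambda_j})$ converges in law, in $L^2_{\mathrm{loc}}(\R^2)$, to Berry's random wave.
\end{enumerate}
\end{thm}

\begin{thm}\label{GOE}
Let $\T$ be arithmetic and $\sigma>0$. Almost surely, for all $m\ge1$ and all bounded continuous $f:\R^m\to\R$,
$$\lim_{J\to\infty}\frac1J\sum_{j\le J}f\big(\varrho_j(\lambda_{j+1}-\lambda_j),\dots,\varrho_j(\lambda_{j+m}-\lambda_{j+m-1})\big)=\int f\,d\mathbf P_m .$$
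\end{thm}

Testing (ii) against $F\mapsto\int_{|y|<1}\theta(F(y))\,dy$ with $\theta$ bounded and Lipschitz, and taking $m=2$ in Theorem~\ref{GOE}, we get two statements that need no rescaling.

\begin{cor}
On an arithmetic torus, almost surely, the value distribution of $\psi_j$ tends to the standard Gaussian along a set of density one, and the ratios of consecutive level spacings have the same limiting distribution as for the GOE.
\end{cor}

\begin{thm}\label{scars}
Let $\T$ be Diophantine and $\sigma>0$. There is a constant $C$ such that almost surely the following holds for every $\epsilon\in(0,1/2)$. For all $j$ outside a set of upper density at most $\epsilon$, there are at most $C\epsilon^{-8}$ frequencies which together carry at least $1-\epsilon$ of the $L^2$ mass of $\psi_j$. In particular, no subsequence of positive upper density equidistributes in phase space.
\end{thm}

\begin{remark}
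We do not treat the null set of tori that are neither arithmetic nor Diophantine, we do not determine the spacing law on Diophantine tori, and we say nothing about the exceptional indices in Theorem~\ref{QE}.
\end{remark}

\subsection{Notation}
Throughout, $X$ is a large power of two and
$$\ell=\log X,\qquad K=\ell^{20},\qquad L=\ell^{500},\qquad \Lambda=X^{100}.$$
Implied constants are deterministic. They may depend on $\LL$, $\sigma$ and fixed test functions. Since $\sum_X\ell^{-5/4}<\infty$, Markov's inequality and the Borel--Cantelli lemma show, for random variables $N_X\ge0$, that
\begin{equation}\label{BC}
\EE N_X\ll X\ell^{-3/2}\quad\Longrightarrow\quad N_X=o(X)\ \text{ almost surely}.
\end{equation}

\section{The effective matrix}

In this section $\T$ is any flat torus. We show that near most energies $H$ may be replaced by a finite matrix with essentially independent entries.

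\subsection{Removing the cutoff}
We need the construction of $H$ with a rate. We use the exponential transformation of Hairer and Labb\'e \cite{HL}, applied to quadratic forms as in \cite{MvZ,MO}.

\begin{lem}\label{cutoff}
Almost surely there are a self-adjoint operator $H$ with compact resolvent and (random) numbers $K_0,C_0$ such that, for every power of two $\Lambda$, we have $H_\Lambda+K_0\ge1$ and
$$\|(H+K_0)^{-1}-(H_\Lambda+K_0)^{-1}\|\le C_0\Lambda^{-1/8}.$$
\end{lem}

\begin{proof}
Put $h_\Lambda=-\sum_{0<|k|\le\Lambda}g_k|k|^{-2}e_k$, so that $\Delta h_\Lambda=V_\Lambda$, and put $Z_\Lambda=|\nabla h_\Lambda|^2-c_\Lambda$. Integration by parts gives
\begin{equation}\label{form}
\langle (H_\Lambda+K_0)e^{h_\Lambda}f,e^{h_\Lambda}f\rangle=\int e^{2h_\Lambda}\big(|\nabla f|^2+(K_0-Z_\Lambda)|f|^2\big).
\end{equation}
The Gaussian field $(-\Delta)^{3/8}(h_{2\Lambda}-h_\Lambda)$ has pointwise variance $O(\Lambda^{-1/2})$. By the Sobolev embedding $H^{3/4,10}\subset C^{1/2}$ we get $\EE\|h_{2\Lambda}-h_\Lambda\|_{C^{1/2}}\ll\Lambda^{-1/4}$. By Wick's formula,
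$$\EE|\widehat Z_{2\Lambda}(k)-\widehat Z_\Lambda(k)|^2\ll\sum_{\substack{a+b=k\\ |a|>\Lambda,\ b\ne0}}\frac1{|a|^2|b|^2}\ll\Lambda^{-2/5}\frac{\log(2+|k|)}{(1+|k|)^{8/5}},$$
so $\EE\|Z_{2\Lambda}-Z_\Lambda\|_{H^{-1/4}}\ll\Lambda^{-1/5}$. Hence $(h_\Lambda,Z_\Lambda)$ converges almost surely in $C^{1/2}\times H^{-1/4}$, at the rate $\Lambda^{-1/8}$.

The standard product estimates give
$$\Big|\int Z\phi f_1f_2\Big|\ll\|Z\|_{H^{-1/4}}\|\phi\|_{C^{1/2}}\|f_1\|_{H^{3/4}}\|f_2\|_{H^{3/4}}.$$
So for $K_0$ large the forms \eqref{form} define uniformly coercive operators $T_\Lambda:H^1\to H^{-1}$, which converge in norm at the same rate. It remains to note that $(H_\Lambda+K_0)^{-1}=e^{h_\Lambda}T_\Lambda^{-1}e^{h_\Lambda}$, and that the limit is compact, positive and injective.
\end{proof}

Now take $\Lambda=X^{100}$. By min-max and the resolvent identity there is an almost surely finite $X_0$ such that, for $X\ge X_0$, the eigenvalues of $H_\Lambda$ below $4X$ are within $1/X$ of those of $H$ with the same index, and the two resolvents differ by at most $1/X$ when $|z|\le4X$ and $\Im z\ge1$.

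\subsection{Distant modes}
A {\em window} is a set
$$W=\{\xi\in\LL: a\le|\xi|^2<b\},\qquad X/2\le a<b\le 3X,\quad b-a\le L^2 .$$
Let $P$ be the projection onto the span of the $e_\xi$ with $\xi\in W$, and $Q=1-P$. On the range of $P$ put
$$V_W=(g_{\xi-\eta})_{\xi,\eta\in W},\qquad D_W=\operatorname{diag}(|\xi|^2)_{\xi\in W},\qquad M_W=D_W+V_W.$$
Let $\mu_1\le\mu_2\le\cdots$ be the eigenvalues of $M_W$, and let $j(W)=\#\{\xi:|\xi|^2<a\}$.

An integer $E\in[X,2X]$ is {\em regular} if $\#\{\xi:||\xi|^2-E|\le y\}\le\ell^3y$ for all $y\ge1$. This is automatic for $y\ge X$, so by the Hardy--Littlewood maximal inequality only $O(X\ell^{-3})$ integers are irregular. We call $E$ {\em admissible} for $W$ if it is regular and $a+L\le E\le b-L$.

\begin{prop}\label{reduction}
Let $E$ be admissible for $W$. There are a deterministic $\beta\ll\ell^4$ and an event $\Omega(W,E)$ of probability $1-O(\ell^{-9})$ on which the following holds if $X\ge X_0$. Whenever $|\mu_i-E|\le K$ and $j=j(W)+i$, we have
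$$|\lambda_j-\beta-\mu_i|\le\ell^{-20},$$
and $\psi_j$ is within $\ell^{-20}$ of a real unit vector in the spectral subspace of $M_W$ for $[\mu_i-\ell^{-20},\mu_i+\ell^{-20}]$.
\end{prop}

We identify functions on $\LL$ with Fourier multipliers, and write $\|\cdot\|_p$ for Schatten norms.

\begin{lem}\label{wick}
For $v:\LL\to[0,\infty)$ we have
$$\EE\|v^{1/2}V_\Lambda v^{1/2}\|_4^4\le3\sigma^4\Big(\sum_\xi v_\xi^2\Big)\Big(\sup_\xi\sum_{|\zeta-\xi|\le\Lambda}v_\zeta\Big)^2 .$$
\end{lem}

\begin{proof}
The trace of the fourth power is a sum over cycles $\xi_1,\dots,\xi_4$ with steps of length at most $\Lambda$. The three Wick pairings force $\xi_1=\xi_3$, $\xi_2=\xi_4$ and $\xi_1+\xi_3=\xi_2+\xi_4$ respectively. The first two obviously contribute at most a third of the bound each. For the last, use $2v_{\xi_1}v_{\xi_3}\le v_{\xi_1}^2+v_{\xi_3}^2$ and note that any three of the points determine the fourth.
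\end{proof}

\begin{proof}[Proof of Proposition~\ref{reduction}]
Put $d_\xi=|\xi|^2-E$, $D=d-\i K$ and $v=(K+|d|)^{-1}$. Regularity and dyadic summation give
\begin{equation}\label{vsums}
\sup_\xi\sum_{|\zeta-\xi|\le\Lambda}v_\zeta\ll\ell^4,\qquad\sum_\zeta v_\zeta^2\ll\frac{\ell^3}K,\qquad\sum_{\zeta\notin W}v_\zeta^2\ll\frac{\ell^3}L .
\end{equation}
(If $|\xi|>3\Lambda$, each term of the first sum is $O(\Lambda^{-2})$.) Define
$$\widetilde V=v^{1/2}V_\Lambda v^{1/2},\qquad\Sigma=PV_\Lambda QD^{-1}QV_\Lambda P,\qquad s=\sigma^2\sum_{\zeta\notin W,\ |\zeta|\le\Lambda}\frac1{d_\zeta},$$
and $\beta=c_\Lambda-s$. Then $s,\beta\ll\ell^4$.

{\em The event.} The matrix $\EE\Sigma$ is diagonal. Its entry at $\xi$ is $\sigma^2\sum 1/D_\zeta$, summed over $\zeta\notin W$ with $|\zeta-\xi|\le\Lambda$. This equals $s+O(K\ell^3/L)$, since recentering the disc costs only $O(\sqrt X/\Lambda)$. In the entry $\Sigma_{\xi\eta}=\sum_\zeta g_{\xi-\zeta}g_{\zeta-\eta}/D_\zeta$, the term $\zeta$ is correlated only with itself and with the term $\xi+\eta-\zeta$. Hence $\Var\Sigma_{\xi\eta}\ll\ell^3/L$, and $\EE\|v^{1/2}(\Sigma-\EE\Sigma)v^{1/2}\|_2^2\ll\ell^{11}/L$. By Lemma~\ref{wick} and Markov's inequality, the event $\Omega(W,E)$ on which
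$$\|\widetilde V\|\le\tfrac1{10},\qquad\|Q\widetilde VQ\|\le\ell^{-100},\qquad\|v^{1/2}(\Sigma-sP)v^{1/2}\|\le\ell^{-100}$$
has probability $1-O(\ell^{-9})$. We work on this event.

{\em Comparison of resolvents.} For $0\le\tau\le1$ let
$$H(\tau)=-\Delta+(1-\tau)PV_\Lambda P+\tau V_\Lambda+\tau^2s,$$
so that $H(0)=M_W\oplus Q(-\Delta)Q$ and $H(1)=H_\Lambda-\beta$. With $z=E+\i K$ and $U=vD$,
$$T:=v^{1/2}(H(\tau)-z)v^{1/2}=U+(1-\tau)P\widetilde VP+\tau\widetilde V+\tau^2sv .$$
Since $|U_\xi|\ge2^{-1/2}$, the operators $T$, $QTQ$ and $T_0=P(U+\widetilde V)P$ have inverses of norm at most $2$. Moreover $QTQ=QUQ+O(\ell^{-100})$. The Schur complement of $QTQ$ in $T$ is therefore
$$T_0+\tau^2v^{1/2}(sP-\Sigma)v^{1/2}+O(\ell^{-100})=T_0+O(\ell^{-100}),$$
whence $PT^{-1}P=T_0^{-1}+O(\ell^{-100})$. Now $(H(\tau)-z)^{-1}=v^{1/2}T^{-1}v^{1/2}$, and likewise $R:=(M_W-z)^{-1}=v^{1/2}T_0^{-1}v^{1/2}$. As $\|Qv^{1/2}\|\le L^{-1/2}$, we obtain
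\begin{equation}\label{rescomp}
\|(H(\tau)-z)^{-1}-R\oplus0\|\ll\ell^{-100}.
\end{equation}
For $X\ge X_0$ the same holds with $H-\beta$ in place of $H(\tau)$.

{\em Conclusion.} Let $u_i$ be orthonormal eigenvectors of $M_W$. Let $\phi$ be a unit eigenvector of $H(\tau)$, or of $H-\beta$, with eigenvalue $\mu$ satisfying $|\mu-E|\le2K$. For real $x$ we have $|(x-z)^{-1}-(\mu-z)^{-1}|\gg K^{-2}\min(|x-\mu|,1)$. Applying \eqref{rescomp} to $\phi$ thus gives
\begin{equation}\label{quasi}
\|Q\phi\|^2+\sum_i\min(|\mu_i-\mu|,1)^2|\langle\phi,u_i\rangle|^2\ll\ell^{-120}.
\end{equation}
In particular $\mu$ is within $O(\ell^{-60})$ of some $\mu_i$. The number of $\mu_i$ within $3K$ of $E$ is $\ll K^2\|R\|_2^2\ll K^2\sum v_\xi^2\ll\ell^{23}$. So all such $\mu$ lie in a set of measure $O(\ell^{-37})$ which does not depend on $\tau$.

The $j$-th eigenvalue of $H(\tau)$ is continuous in $\tau$, and it equals $\mu_i$ at $\tau=0$ because $a<\mu_i<b$. Hence it moves by $O(\ell^{-37})$. This proves the first assertion, and the second follows from \eqref{quasi} with $\phi=\psi_j$.
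\end{proof}

\subsection{Nearby modes}
A window is {\em free} if every solution of $\xi_1+\xi_2+\xi_3+\xi_4=0$ in $W$ cancels in pairs. The next lemma is proved in Section~\ref{quadruples}.

\begin{lem}\label{free}
There is a set of $O(L^8\sqrt X)$ lattice points such that every window which avoids it is free.
\end{lem}

In a free window, a nonzero difference $\xi-\eta$ occurs again only as $(-\eta)-(-\xi)$. Pass to the real basis $\sqrt2\cos\langle\xi,x\rangle$, $\sqrt2\sin\langle\xi,x\rangle$, indexed by the pairs $\pm\xi$. The four entries of $V_W$ that link two different pairs are
$$\Re g_{\xi-\eta}\pm\Re g_{\xi+\eta},\qquad-\Im g_{\xi+\eta}\pm\Im g_{\xi-\eta}.$$
They are independent $N(0,\sigma^2)$ variables. The diagonal block of the pair $\pm\xi$ is
\begin{equation}\label{block}
\begin{pmatrix}\Re g_{2\xi}&-\Im g_{2\xi}\\-\Im g_{2\xi}&-\Re g_{2\xi}\end{pmatrix},
\end{equation}
and all these $2\times2$ blocks are independent, up to symmetry.

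Add to each block \eqref{block} an independent copy of it and an independent $N(0,\sigma^2)$ multiple of the identity. On an enlarged probability space this gives
\begin{equation}\label{complete}
\GG=V_W+B,
\end{equation}
where $\GG$ is a GOE matrix with off-diagonal variance $\sigma^2$, and $B$ is block diagonal, centered Gaussian and independent of $V_W$. By Jensen's inequality, $\EE\|V_W\|\le\EE\|\GG\|\le2\sigma|W|^{1/2}$. The same remarks apply to any symmetric subset of $W$.

Finally, different windows are mostly independent.

\begin{lem}\label{LLN}
For each $X$, take a deterministic family of nonempty windows with $|W|\le L^3$, such that no lattice point lies in more than $L^3$ of them. Let $T_W\ll L^3$ be a function of $M_W$. Then almost surely $\sum_W(T_W-\EE T_W)=o(X)$.
\end{lem}

\begin{proof}
The variable $T_W$ depends on at most $L^6$ coefficients $g_k$. If $k\ne0$ is a difference of two points of a window $W'$, then $W'$ meets the strip $|2\langle\zeta,k\rangle+|k|^2|\le L^2$. This strip contains $O(L^2\sqrt X)$ lattice points with $|\zeta|^2\le3X$. So $T_W$ is independent of all but $O(L^{11}\sqrt X)$ of the $T_{W'}$, and the sum has variance $O(L^{20}X^{3/2})$. Apply Chebyshev's inequality and the Borel--Cantelli lemma.
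\end{proof}

\section{Clusters on arithmetic tori}\label{clusters}

In Sections~\ref{clusters}--\ref{sec:GOE} the torus is arithmetic. Dilating $\LL$ only rescales $H$ and $\sigma$, so after a similarity we may assume that $\LL$ has finite index in the ring of integers $\mathcal O$ of an imaginary quadratic field. Viewing $\xi$ as a complex number, put
$$r(n)=\#\{\xi\in\LL:|\xi|^2=n\},\qquad w_k(n)=\sum_{|\xi|^2=n}\Big(\frac\xi{|\xi|}\Big)^k,\qquad S=\{n\ge1:r(n)>0\}.$$
A set $S_1\subset S$ has {\em full weight} if $\sum_{n\le x,\,n\notin S_1}r(n)=o(x)$. Let $j(n)=\#\{\xi:|\xi|^2<n\}$. If $S_1$ has full weight, the indices $j(n)+i$ with $n\in S_1$ and $1\le i\le r(n)$ have density one.

For $n\in S\cap[X,2X)$ let $W_n$ be the window with $a=n-L$ and $b=n+L$. Let $\cE_n$ be the real Laplace eigenspace with eigenvalue $n$, and $V_n$ the compression of $V$ to $\cE_n$.

\begin{prop}\label{cluster}
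There are $c>0$ and a set $S_1$ of full weight with the following properties. Let $n\in S_1\cap[X,2X)$ and $N=r(n)$. Then $\ell^c\le N\le\ell$, the integer $n$ is regular, $W_n$ is free, and $w_k(n)=o(N)$ for each fixed $k\ne0$.

Moreover there are numbers $x_1\le\dots\le x_N$ determined by $M_{W_n}$, a deterministic $\beta_n\ll\ell^4$, and random symmetric operators $A(x)$ on $\cE_n$, defined for $|x|\le4\sigma\sqrt N$, independent of $V_n$ and of norm $O(N^{0.43})$, such that outside an event of probability $O(\ell^{-9})$ the following hold for $1\le i\le N$.
\begin{enumerate}
\item[(a)] We have $|x_i|\le4\sigma\sqrt N$, and the $i$-th eigenvalue $\nu_i(x)$ of $V_n+A(x)$ satisfies $\nu_i(x)-x=(1+O(N^{-0.14}))(x_i-x)$.
\item[(b)] If $X\ge X_0$ then $|\lambda_{j(n)+i}-n-\beta_n-x_i|\le\ell^{-20}$.
\item[(c)] If $X\ge X_0$ then $\psi_{j(n)+i}$ is within $O(N^{-0.07})$ of a unit vector $u\in\cE_n$ with $\|(V_n-x_i)u\|\ll N^{0.43}$.
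\end{enumerate}
\end{prop}

\subsection{Preliminary Results}
The proof rests on mean value estimates, which we prove in Section~\ref{means}, and on a sieve bound.

\begin{prop}\label{meanvalues}
There is $c>0$ such that, for $y\ge1$ and fixed $k\ne0$,
$$\sum_{n\le x}r(n)^{3/2}\ll x(\log x)^{\sqrt2-1},\qquad\sum_{\substack{n\le x\\r(n)\le y}}r(n)\ll\frac{xy}{(\log x)^{2c}},\qquad\sum_{n\le x}|w_k(n)|=o(x).$$
\end{prop}

\begin{thm}[Holowinsky {\cite[Theorem 2]{Hol}}]\label{sieve}
Let $f_1,f_2$ be nonnegative multiplicative functions bounded by the divisor function $\tau$. For $\epsilon>0$, $x$ large in terms of $\epsilon$, and $0<|h|\le x$,
$$\sum_{n\le x}f_1(n)f_2(n+h)\ll\frac{x\,\tau(|h|)}{(\log x)^{2-\epsilon}}\prod_{p\le x}\Big(1+\frac{f_1(p)}p\Big)\Big(1+\frac{f_2(p)}p\Big).$$
\end{thm}

We also use two standard Gaussian facts \cite{LT}. A $\kappa$-Lipschitz function of independent standard Gaussians exceeds its mean by $\kappa t$ with probability at most $e^{-t^2/2}$. And if $\mathsf X$ has $N$ columns and independent standard Gaussian entries, then Chevet's inequality gives $\EE\|v^{1/2}\mathsf X\|\ll(\sum v)^{1/2}+(N\max v)^{1/2}$ for diagonal $v\ge0$.

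\subsection{Proof of Proposition~\ref{cluster}}
Take $c$ from Proposition~\ref{meanvalues}. We choose $S_1$ so that its elements $n\in[X,2X)$ have the following properties.
\begin{enumerate}
\item\label{p1} The multiplicity is large, but not too large: $\ell^c\le r(n)\le\ell^{0.85}$.
\item\label{p2} The directions equidistribute: $w_k(n)=o(r(n))$ for each $k\ne0$.
\item\label{p3} The level is isolated: $r(n+h)=0$ for $0<|h|<\ell^{0.49}$.
\item\label{p4} The other levels are light: $\sum_{0<|h|\le L}r(n+h)/|h|\le\ell^{c/100}$.
\item\label{p5} The integer $n$ is regular and $W_n$ is free.
\end{enumerate}
That $S_1$ may be taken of full weight is shown in Section~\ref{fullweight}.

Let $W'$ consist of the $\zeta\in W_n$ with $|\zeta|^2\ne n$, and write
$$M_{W_n}-n=\begin{pmatrix}V_n&C^{\mathsf T}\\C&d+V'\end{pmatrix},\qquad d_\zeta=|\zeta|^2-n\quad(\zeta\in W').$$
By Property~\ref{p5}, the matrices $V_n$, $C$, $V'$ are independent, and $C$ has independent $N(0,\sigma^2)$ entries. Put $v=1/|d|$. Properties \ref{p1}, \ref{p3} and \ref{p4} give
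$$\sum v_\zeta\le N^{0.01},\qquad\max v_\zeta\le\ell^{-0.49}\le N^{-0.57}.$$
By Lemma~\ref{wick} and Chevet's inequality, $\EE\|v^{1/2}V'v^{1/2}\|\ll N^{-0.13}$ and $\EE\|v^{1/2}C\|\ll N^{0.215}$. These two norms are Lipschitz in the underlying Gaussians, with constants $O(\max v)$ and $O(\max v^{1/2})$. So with probability $1-e^{-c'N}$, for some $c'>0$,
\begin{equation}\label{outer}
\|v^{1/2}V'v^{1/2}\|\le\tfrac14,\qquad\|v^{1/2}C\|\ll N^{0.215},
\end{equation}
and in the same way $\|V_n\|\le3\sigma\sqrt N$. Note that $e^{-c'N}\ll\ell^{-9}$. If \eqref{outer} fails we put $A(x)=0$. From now on assume all three bounds.

Let $|x|\le4\sigma\sqrt N$ and $M'(x)=d+V'-x$. Since $|x|\max v=o(1)$, the matrix $v^{1/2}M'(x)v^{1/2}$ is within $1/2$ of $\operatorname{sign}(d)$. It therefore has an inverse of norm at most $2$, and its number of negative eigenvalues is $i_0=\#\{\zeta\in W':d_\zeta<0\}$. Define
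$$\Gamma(x)=M'(x)^{-1}C,\qquad A(x)=-C^{\mathsf T}\Gamma(x),\qquad x_i=\mu_{i_0+i}-n .$$
Then $\|\Gamma\|\ll N^{-0.07}$, $\|A\|\ll N^{0.43}$, and $A'(x)=-\Gamma^{\mathsf T}\Gamma$. So $\nu_i$ is nonincreasing, with Lipschitz constant $O(N^{-0.14})$, and $\nu_i(x)-x$ has exactly one zero in our range.

The Schur complement of $M'(x)$ in $M_{W_n}-n-x$ is $V_n+A(x)-x$. By additivity of inertia,
$$\#\{i:\mu_i<n+x\}=i_0+\#\{i:\nu_i(x)<x\}.$$
Hence the zero of $\nu_i(x)-x$ is $x_i$, and (a) follows. Since $j(W_n)+i_0=j(n)$ and $|x_i|\le K$, Proposition~\ref{reduction} with $E=n$ gives (b).

That proposition also places $\psi_{j(n)+i}$ within $\ell^{-20}$ of a real unit vector $(\phi_1,\phi_2)$ for which $(f_1,f_2)=(M_{W_n}-n-x_i)(\phi_1,\phi_2)$ has norm at most $\ell^{-20}$. Solving the second row, with $x=x_i$, we find
$$\phi_2=-\Gamma\phi_1+M'^{-1}f_2,\qquad(V_n+A-x_i)\phi_1=f_1-\Gamma^{\mathsf T}f_2 .$$
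So (c) holds with $u=\phi_1/\|\phi_1\|$.\qed

\subsection{Proof that $S_1$ has full weight}\label{fullweight}
We show that the $n\in[X,2X)$ violating any one property have total weight $\sum r(n)=o(X)$.

\subsubsection{Property (\ref{p1})}
By Proposition~\ref{meanvalues} this weight is $\ll X\ell^{-c}+X\ell^{\sqrt2-1-0.425}$, and $\sqrt2-1<0.425$.

\subsubsection{Property (\ref{p2})}
Proposition~\ref{meanvalues} and dominated convergence give
$$\sum_{n<2X}\sum_{k\ne0}2^{-|k|}|w_k(n)|\le\delta_X^2X$$
for some $\delta_X\to0$. Remove those $n$ for which the inner sum exceeds $\delta_Xr(n)$.

\subsubsection{Properties (\ref{p3}) and (\ref{p4})}
Let $r_*(n)$ be the number of ideals of $\mathcal O$ of norm $n$. It is multiplicative, $r\le6r_*\le6\tau$, and $r_*(p)$ is $2$ at split primes and $0$ at inert primes. Apply Theorem~\ref{sieve} with $f_1=r_*$, and with $f_2$ equal first to the indicator of $r_*>0$ and then to $r_*$. For $0<|h|\le L$ this gives
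$$\sum_{\substack{n<2X\\r(n+h)>0}}r(n)\ll_\epsilon X\ell^{-1/2+\epsilon}\tau(|h|),\qquad\sum_{n<2X}r(n)r(n+h)\ll_\epsilon X\ell^{\epsilon}\tau(|h|).$$
Summing the first bound over $|h|<\ell^{0.49}$ gives Property~\ref{p3}. Dividing the second by $|h|$ and summing gives $O(X\ell^\epsilon(\log L)^2)$, so Property~\ref{p4} follows from Markov's inequality.

\subsubsection{Property (\ref{p5})}
It fails for $O(X\ell^{-3}+L^9\sqrt X)$ integers, by Lemma~\ref{free}. By Property~\ref{p1} we may assume that each has weight at most $\ell$.

\section{Proof of Theorem~\ref{QE}}

We show that every Lipschitz observable takes nearly the same value on an eigenfunction as on a random unit vector of $\cE_n$. Random vectors of eigenspaces were introduced into the subject by Zelditch \cite{Zelditch}, and the net argument below is the one in Milman's proof of Dvoretzky's theorem.

\begin{lem}\label{lipschitz}
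Let $n\in S_1\cap[X,2X)$ and $N=r(n)$. Let $\Phi_1,\dots,\Phi_N$ be deterministic $1$-Lipschitz functions on the unit ball of $L^2(\T;\R)$, with means $\overline\Phi_p$ over the unit sphere of $\cE_n$. Outside an event of probability $O(\ell^{-9})$, if $X\ge X_0$, then for all $1\le i,p\le N$,
$$|\Phi_p(\psi_{j(n)+i})-\overline\Phi_p|\ll N^{-0.01}.$$
\end{lem}

\begin{proof}
Complete $V_n$ to a GOE matrix $\GG=V_n+B$ as in \eqref{complete}. For any fixed $D$, with probability $1-O(N^{-D})$ we have $\|B\|\le N^{0.1}$ and, by the local semicircle law \cite{EYY}, no interval of length $2N^{0.46}$ contains more than $k=\lfloor N^{0.97}\rfloor$ eigenvalues of $\GG$. We take $D=9/c$.

The vector $u$ of Proposition~\ref{cluster}(c) then satisfies $\|(\GG-x_i)u\|\ll N^{0.43}$. So $u$, and with it $\psi_{j(n)+i}$, is within $O(N^{-0.03})$ of a unit vector in the span of $k$ consecutive eigenvectors of $\GG$.

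There are at most $N$ such spans, and each is a uniformly distributed $k$-dimensional subspace of $\cE_n$. Put $\delta=N^{-0.01}$. Rotating a fixed $\delta$-net, we get a net of the unit sphere of the span which consists of at most $(3/\delta)^k$ points, each uniformly distributed on the sphere of $\cE_n$. By L\'evy's concentration inequality, the probability that $|\Phi_p-\overline\Phi_p|>2\delta$ somewhere on one of these spheres, for some $p$, is at most
$$2N^2(3/\delta)^k\exp(-c'N^{0.98})\ll\ell^{-9}.\qedhere$$
\end{proof}

Take a countable family of Lipschitz observables, which may depend on $n$ but have Lipschitz constants bounded in $n$. Normalize them, and apply the lemma to the first $r(n)$ of them. By \eqref{BC}, almost surely the $n$ for which the exceptional event occurs have weight $o(X)$. So almost surely there is a set of indices $j=j(n)+i$ of density one along which $\Phi(\psi_j)-\overline\Phi\to0$ for every $\Phi$ in the family. This conclusion does not involve the auxiliary matrices $B$. It remains to choose the family and compute the means.

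For (i), take the real and imaginary parts of $\Phi(u)=\langle\Op(a)u,u\rangle$, where $a(x,e^{\i\theta})=e^{\i\langle\zeta,x\rangle+\i k\theta}$. The mean is the normalized trace of $\Op(a)$ on the eigenspace. It vanishes if $\zeta\ne0$ and equals $w_k(n)/r(n)$ if $\zeta=0$, so it tends to the mean of $a$. These operators have norm at most one, and a general smooth $a$ has an absolutely summable Fourier series. This proves (i).

For (ii), let $\mathcal B$ be a disc of integer radius about the origin. Let $\phi$ run through a countable family of bounded Lipschitz functions on $L^2(\mathcal B)$ that determines convergence in law, and put
$$\Phi(u)=\int_\T\phi\big(u(x+\cdot/\sqrt n)\big)\,dx .$$
For any scale $t$ we have
\begin{equation}\label{scale}
\int_\T\|u(x+t\,\cdot)\|^2_{L^2(\mathcal B)}\,dx=|\mathcal B|\,\|u\|^2,
\end{equation}
so $\Phi$ is Lipschitz, uniformly in $n$.

Let $\gamma$ be the isotropic Gaussian vector in $\cE_n$ with $\EE\|\gamma\|^2=1$. Then $\|\gamma\|\to1$ in mean, so by stationarity $\overline\Phi=\EE\phi(\gamma(\cdot/\sqrt n))+o(1)$. The Gaussian field $\gamma(\cdot/\sqrt n)$ has covariance
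$$\frac1{r(n)}\sum_{|\xi|^2=n}e^{\i\langle\xi/|\xi|,y\rangle}\longrightarrow J_0(|y|),$$
because $w_k(n)=o(r(n))$. It is bounded in $H^1(\mathcal B)$ in mean square, so it converges in law in $L^2(\mathcal B)$ to Berry's wave.

Finally we may replace $\sqrt n$ by $\sqrt{\lambda_j}$. By \eqref{scale} it is enough to do so for the vector $u\in\cE_n$ of Proposition~\ref{cluster}(c). There the error is $O(|\sqrt{n/\lambda_j}-1|)$ in $L^2(\T\times\mathcal B)$, and $\lambda_j=n+O(\ell^4)$. This proves (ii).\qed

\section{Proof of Theorem~\ref{GOE}}\label{sec:GOE}

\subsection{Preliminary Results}
Let $\msc$ be the Stieltjes transform of $\rsc$. A {\em Wigner matrix} is a real symmetric $N\times N$ matrix $Y$ whose entries on and above the diagonal are independent and centered, with each moment of $\sqrt NY_{ab}$ bounded uniformly, and with variance $1/N$ off the diagonal. Let $\GG_0$ be a GOE matrix with this normalization. We use special cases of two known theorems.

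\begin{thm}[{\cite[Theorem 1.9 and Remark 1.10]{HKR}}]\label{locallaw}
Let $Y$ be a Wigner matrix and let $A$ be deterministic and symmetric, with $\|A\|\to0$. Fix a compact $I\subset(-2,2)$ and $\tau,D>0$. With probability $1-O(N^{-D})$,
$$(Y+A-z)^{-1}_{aa}=\msc(z)+o(1)$$
uniformly for all $a$, $\Re z\in I$ and $N^{-1+\tau}\le\Im z\le10$.
\end{thm}

(The deterministic approximation in \cite{HKR} is $(A-z-m)^{-1}$, where $m$ is its own normalized trace. In the bulk this is $\msc+o(1)$ in norm when $\|A\|\to0$.)

\begin{thm}[{\cite[Theorem 2.2]{LSY}}]\label{DBM}
Let $Y_0$ be a deterministic symmetric matrix with $\|Y_0\|\le N^{O(1)}$, and $m_0(z)=N^{-1}\Tr(Y_0-z)^{-1}$. Suppose $\Im m_0(x+\i\eta)\asymp1$ for $|x-e|\le N^{-1/4}$ and $N^{-3/4}\le\eta\le10$. Put $t=N^{-2/3}$, let $m_t$ be the solution of $m_t(z)=m_0(z+tm_t(z))$ in the upper half plane, and put $\rho_t=\pi^{-1}\Im m_t(e+\i0)$. Then the correlation functions of the eigenvalues of $N\rho_t(Y_0+\sqrt t\,\GG_0-e)$ converge vaguely to those of $\Sine$.
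\end{thm}

\subsection{Universality for one cluster}
The blocks \eqref{block} are traceless, so $V_n$ has no GOE component and Theorem~\ref{DBM} does not apply directly. A gauge transformation lets us follow the usual three-step strategy, described in \cite{LSY}.

\begin{prop}\label{universality}
Let $n\to\infty$ in $S_1$, $N=r(n)$ and $Y=V_n/(\sigma\sqrt N)$. Let $A$ be deterministic and symmetric with $\|A\|\to0$, and fix $e\in(-2,2)$. Then the eigenvalues of $N\rsc(e)(Y+A-e)$ converge in law to $\Sine$.
\end{prop}

\begin{proof}
Replace $e_\xi$ by $e^{\i\theta_\xi}e_\xi$, with $\theta_{-\xi}=-\theta_\xi$. This is an orthogonal change of the real basis, and it multiplies $g_{\xi-\eta}$ by $e^{\i(\theta_\eta-\theta_\xi)}$. Choose $\theta_\xi$ as a function of $\arg g_{2\xi}$ modulo $\pi$, so that $g_{2\xi}$ becomes $\pm\i|g_{2\xi}|$, and condition on all $\theta_\xi$. The signs are fair, the other coefficients keep their joint law, and $A$ is replaced by a deterministic conjugate.

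By \eqref{block}, $Y$ is now a Wigner matrix with zero diagonal. Its off-diagonal entries are Gaussian, except for the $N/2$ {\em special} entries $\pm|g_{2\xi}|/(\sigma\sqrt N)$. Hence
$$Y_s=\sqrt{1-s}\,Y+\sqrt s\,\GG_0\qquad(0\le s\le t=N^{-2/3}),$$
with $\GG_0$ independent, is also a Wigner matrix.

By Theorem~\ref{locallaw}, after a trivial rescaling, $Y_0'=\sqrt{1-t}\,Y+A$ satisfies the hypotheses of Theorem~\ref{DBM} with probability tending to one, and its $m_0$ is $\msc+o(1)$ in the range stated there. For $z$ near $e$, the map $m\mapsto m_0(z+tm)$ sends any small fixed disc about $\msc(e)$ into itself, so $\rho_t\to\rsc(e)$. The process $\Sine$ is determined by its correlation functions. Therefore the proposition holds for $Y_t$ in place of $Y$.

To remove the Gaussian component we compare Laplace functionals. For $0\le f\in C_c^\infty(\R)$ let $\Phi(M)=\exp(-\Tr f(N(M-e)))$. Let $u_j$ be the eigenvectors of $Y_s+A$, with eigenvalues $e+p_j/N$, and put
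$$Z=\max_a\,N\sum_j\frac{u_j(a)^2}{1+|p_j|}.$$
We have $\sum_{|p_j|\le N\eta}u_j(a)^2\le2\eta\Im(Y_s+A-e-\i\eta)^{-1}_{aa}$. So Theorem~\ref{locallaw} with $\tau=0.01$, dyadic summation and the trivial bound $Z\le N$ give $\EE Z^2\ll N^{0.02}$, uniformly in $s$.

Let $\partial$ be the derivative in the entry $(a,b)$, that is, in the direction of a symmetric matrix $\mathsf E$ supported on $(a,b)$ and $(b,a)$. The first two derivatives of the trace are
$$N\sum_jf'(p_j)\langle u_j,\mathsf Eu_j\rangle,\qquad N^2\sum_{j,k}\frac{f'(p_j)-f'(p_k)}{p_j-p_k}\langle u_j,\mathsf Eu_k\rangle^2 .$$
The divided difference is $\ll(1+|p_j|)^{-1}(1+|p_k|)^{-1}$. Hence $\partial\Phi\ll Z$ and $\partial^2\Phi\ll Z+Z^2$. Now
$$\frac d{ds}\EE\Phi(Y_s+A)=\sum_{a\le b}\EE\Big[\Big(\frac{(\GG_0)_{ab}}{2\sqrt s}-\frac{Y_{ab}}{2\sqrt{1-s}}\Big)\partial\Phi\Big].$$
Integrate by parts in all Gaussian variables. The two terms cancel, except at the $O(N)$ diagonal and special entries. Each of these contributes
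$$\ll N^{-1}\EE(Z+Z^2)+N^{-1/2}(\EE Z^2)^{1/2}\ll N^{-0.49}.$$
So $\EE\Phi(Y_t+A)-\EE\Phi(Y+A)\ll tN^{0.51}\to0$.
\end{proof}

\subsection{Averaging over the spectrum}
Fix $m$ and $0\le f\in C_c(\R^m)$. For $n\in S_1$ and $N=r(n)$ put
$$T_n=\sum_{i\le N-m}f\big(\varrho_{j(n)+i}(x_{i+1}-x_i),\dots,\varrho_{j(n)+i}(x_{i+m}-x_{i+m-1})\big).$$
We claim that
\begin{equation}\label{ETn}
\EE T_n/N\to\int f\,d\mathbf P_m .
\end{equation}

Let $y_i=x_i/(\sigma\sqrt N)$, and for $|e|<2$ let $\Xi_e$ be the point process $\{N\rsc(e)(y_i-e)\}$. Condition on $A(\sigma\sqrt Ne)$, which is independent of $V_n$ and has norm $o(\sqrt N)$. Propositions \ref{universality} and \ref{cluster}(a) show that $\Xi_e\to\Sine$ in law. Also $x_i=\nu_i(x_i)$ is within $\|A(x_i)\|+\|B\|$ of the $i$-th eigenvalue of $\GG$. Hence $\max_i|y_i-\gamma_{j(n)+i}|\to0$ in probability.

Fix $0\le\chi\in C_c(\R)$ with $\int\chi=1$. For an ordered configuration $\Xi=\{p_i\}$ let
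$$F(\Xi)=\sum_i\chi(p_i)f(p_{i+1}-p_i,\dots,p_{i+m}-p_{i+m-1}).$$
This functional is nonnegative and continuous at almost every configuration of $\Sine$. Its mean under $\Sine$ is $\int f\,d\mathbf P_m$, by the definition of the Palm measure.

Let $I\subset(-2,2)$ be a compact interval, and consider $\int_I\rsc(e)F(\Xi_e)\,de$. The $i$-th point contributes only when $e=y_i+O(1/N)$, and $\int_I\rsc(e)\chi(N\rsc(e)(y_i-e))\,de\le(1+o(1))/N$. So the integral is always bounded and, by uniform continuity of $f$, it is at most $T_n/N+o(1)$ with probability tending to one. Fatou's lemma gives
$$\liminf\frac{\EE T_n}N\ge\int_I\rsc\cdot\int f\,d\mathbf P_m .$$
Let $I$ increase to $(-2,2)$. The measures $f\mapsto\EE T_n/N$ have mass at most one, and we have shown that each of their vague limits dominates the probability measure $\mathbf P_m$. This proves \eqref{ETn}.

Since $T_n$ is a function of $M_{W_n}$ and $|W_n|\le\ell^3L$, Lemma~\ref{LLN} applies. Almost surely, for every rational $\theta\in(1,2]$,
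$$\sum_{n\in S_1\cap[X,\theta X)}T_n=\int f\,d\mathbf P_m\sum_{X\le n<\theta X}r(n)+o(X).$$
By Proposition~\ref{cluster}(b) and \eqref{BC}, the gaps between the $x_i$ agree with those between the $\lambda_{j(n)+i}$ up to $2\ell^{-20}$, apart from a set of $n$ of weight $o(X)$. This error is harmless because $\varrho_j\ll\ell$. The last $m$ indices of each cluster are negligible because $r(n)\to\infty$.

Summing over powers of two, and using that $\theta$ runs through a dense set, we obtain the limit in Theorem~\ref{GOE} for our $f$. A countable family of such $f$ determines vague convergence, and $\mathbf P_m$ has mass one. The theorem follows.\qed

\section{Proof of Theorem~\ref{scars}}

The matrix $M_W$ is a model of Rosenzweig--Porter type at critical coupling (cf.\ \cite{vSW}), with deterministic diagonal. We first show that the noise does not make levels pile up, and then that a bounded density of levels forces localization.

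Let $W$ be a free window, and work in the real basis. For a symmetric matrix $M$ write $G(z)=(M-z)^{-1}$ and
$$\rho(E)=\Im\Tr G(E+\i)=\|G(E+\i)\|_2^2,\qquad\Psi(M)=\int_\R\rho(E)^2\,dE .$$
Note that $\int\rho=\pi|W|\le2\Psi(M)$.

\subsection{The density of levels}
The next proof uses the classical complex Burgers equation for Dyson's Brownian motion.

\begin{lem}\label{density}
We have $\EE\Psi(M_W)\ll\Psi(D_W)$.
\end{lem}

\begin{proof}
Let $M=D_W+\sqrt t\,V_W$ and $m(z)=\Tr G(z)=\phi+\i\rho$. Let $V'$ be an independent copy of $V_W$, with expectation $\EE'$. Gaussian interpolation gives
$$\frac d{dt}\EE\Psi(M)=\EE\int\Big(2\rho\,\Im\EE'\Tr(G^2V'GV')+\EE'(\Im\Tr G^2V')^2\Big)dE,$$
where everything is evaluated at $z=E+\i$. There $\|G\|\le1$ and $\|G^2\|_1=\rho$. By \eqref{complete}, $\EE'V'GV'=\sigma^2m+O(1)$ in operator norm, and $\EE'|\Tr G^2V'|^2\ll\|G^2\|_2^2\le\rho$. So the integrand is
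$$2\sigma^2\rho\,\Im(mm')+O(\rho^2+\rho).$$
We have $\Im(mm')=(\rho\phi)'$. Writing $\eta=\Im z$, integration by parts and the Cauchy--Riemann equations give
$$\int2\rho(\rho\phi)'\,dE=\int\rho^2\phi'\,dE=\frac13\,\frac\partial{\partial\eta}\int\rho^3\,dE\le0,$$
because the Poisson semigroup contracts $L^3$. Hence $\frac d{dt}\EE\Psi\le C\,\EE\Psi$, and Gronwall's lemma finishes the proof.
\end{proof}

\subsection{Localization}
Fix $\epsilon\in(0,1)$, put $\delta=\epsilon^9$, and for $M=M_W$ define
$$\Theta(E)=\sum_a\min\big(\Im G_{aa}(E+\i),\delta\big)\le\rho(E).$$
Call an eigenvalue $\mu_i$ {\em bad} if $\Theta(\mu_i)>\epsilon$. The proof of the next lemma uses a weak $L^1$ bound of the kind familiar from \cite{AM}.

\begin{lem}\label{bad}
The expected number of bad eigenvalues is $\ll\epsilon\Psi(D_W)$, uniformly in $\epsilon$.
\end{lem}

\begin{proof}
Fix an index $a$. Let $G^{(a)}$ and $\rho^{(a)}$ refer to the minor in which $a$ is removed. By interlacing, $|\rho-\rho^{(a)}|\le2$. Condition on the minor and on $M_{aa}$. By \eqref{block}, the remaining entries $b_k$ of column $a$ are independent centered Gaussians of variance at most $\sigma^2$. Schur's formula reads $G_{aa}=-1/(f+\Delta)$, where
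$$f(z)=z-M_{aa}+\sum_k\Var(b_k)\,G^{(a)}_{kk}(z)$$
and $\Delta$ is the fluctuation of $b^{\mathsf T}G^{(a)}b$. At $z=E+\i$ we have $1\le\Im f\le1+\sigma^2\rho^{(a)}$ and $\EE|\Delta|^2\le2\sigma^4\rho^{(a)}$.

Let $R\ge1$. If $|\Delta|\le|f|/2$ then $\Im G_{aa}\le4(\Im f+|\Delta|)/|f|^2$, and in any case $\Im G_{aa}\le1$. By Chebyshev's inequality, the conditional mean of $\Im G_{aa}$ is thus $\ll R/|f|^2$ wherever $\rho^{(a)}\le R+2$.

For $y>0$, the function $-1/(f+\i y)$ maps the upper half plane to itself and is asymptotic to $-1/z$. So it is the Stieltjes transform of a probability measure, and its imaginary part has integral $\pi$ along $\Im z=1$. That imaginary part is at least $1/(4y)$ where $|f|\le y$. Therefore $|\{E:|f(E+\i)|\le y\}|\le4\pi y$, and
$$\EE\int_{\rho\le R}\min(\Im G_{aa},\delta)\,dE\ll\EE\int\min\Big(\delta,\frac R{|f|^2}\Big)dE\ll\sqrt{R\delta}.$$
Sum over $a$ and use $\int_{\rho>R}\Theta\le\Psi(M)/R$. With $R=\delta^{-1/3}$, Lemma~\ref{density} gives
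$$\EE\int\Theta\,dE\ll\epsilon^3\Psi(D_W).$$

Moving $E$ by at most $1$ changes $\Im G_{aa}(E+\i)$ by a factor less than $3$. So if $\mu_i$ is bad, then $\Theta>\epsilon/3$ on $[\mu_i-1,\mu_i+1]$. The number of bad eigenvalues is therefore
$$\ll\int_{\Theta>\epsilon/3}\rho\,dE\le\Psi(M)^{1/2}\Big(\frac3\epsilon\int\Theta\,dE\Big)^{1/2}.$$
Take expectations and apply the Cauchy--Schwarz inequality.
\end{proof}

Suppose that $\mu_i$ is not bad. Then the set $\mathcal F=\{a:\Im G_{aa}(\mu_i+\i)\ge\delta\}$ has at most $\epsilon/\delta=\epsilon^{-8}$ elements. Every unit vector $u$ in the spectral subspace for $[\mu_i-1,\mu_i+1]$ has $u(a)^2\le2\Im G_{aa}(\mu_i+\i)$, and so
\begin{equation}\label{localized}
\sum_{a\notin\mathcal F}u(a)^2\le2\Theta(\mu_i)\le2\epsilon .
\end{equation}

\subsection{Conclusion}
Let $\T$ be Diophantine, and let $n(t)=\#\{\xi:t\le|\xi|^2<t+1\}$ for integers $t$. As we recall in Section~\ref{pairs},
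\begin{equation}\label{EMM}
\sum_{t\le3X}n(t)^2\ll X .
\end{equation}
Divide $[X,2X)$ into equal intervals of length between $L^2/2$ and $L^2$, and consider the corresponding windows. The numbers $j(W)+i$, with $1\le i\le|W|$, run once through the indices of the Laplace eigenvalues in $[X,2X)$.

Discard the windows that are empty, are not free, or have $|W|>L^3$. By Lemma~\ref{free}, those of the last two kinds cover a length $O(X/L)$. By \eqref{EMM} and Cauchy--Schwarz they contain $o(X)$ points. By \eqref{EMM} and Young's inequality, the remaining windows satisfy $\sum_W\Psi(D_W)\ll X$. Lemmas \ref{bad} and \ref{LLN} now show that almost surely, for large $X$, they have $O(\epsilon X)$ bad eigenvalues in total.

We next count the $\mu_i$ to which Proposition~\ref{reduction} does not apply. Since $\EE\|V_W\|\ll L^{3/2}$, with probability $1-O(L^{-1/4})$ the integer nearest to each $\mu_i$ lies in $[a-L^{7/4},b+L^{7/4}]$. Let $\mathcal I_W$ be the set of integers $E$ in this interval for which $E$ is not admissible or $\Omega(W,E)$ fails. Then $\sum_W\EE|\mathcal I_W|\ll X\ell^{-3}$. The number of $\mu_i$ within $1/2$ of $\mathcal I_W$ is $\ll(|\mathcal I_W|\Psi(M_W))^{1/2}$. By Lemma~\ref{density} and Cauchy--Schwarz, the expected number of eigenvalues lost in these two ways is $O(X\ell^{-3/2})$. By \eqref{BC} the number itself is almost surely $o(X)$.

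For every other index $j=j(W)+i$, Proposition~\ref{reduction} and \eqref{localized} show that $\psi_j$ has mass at least $1-3\epsilon$ on at most $2\epsilon^{-8}$ frequencies. The exceptional indices have upper density $O(\epsilon)$. Letting $\epsilon$ run through negative powers of two and rescaling it, we get the first assertion.

Finally, take a subsequence of positive upper density, and $\epsilon$ smaller than that density. For infinitely many of its members, the distribution of the direction $\xi/|\xi|$ under the weights $|\langle\psi_j,e_\xi\rangle|^2$ has an atom of mass $\gg\epsilon^8$. Every weak limit of these distributions has an atom, so it is not uniform.\qed

\section{Number theoretic background}

\subsection{Mean values of multiplicative functions}\label{means}
We prove Proposition~\ref{meanvalues}, adapting the treatment of $w_k$ in \cite{KU}. We use the following standard bound \cite[Chapter 0]{HT}: if $f$ is multiplicative and $0\le f(p^e)\le(e+1)^2$, then
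\begin{equation}\label{HR}
\sum_{n\le x}f(n)\ll\frac x{\log x}\exp\Big(\sum_{p\le x}\frac{f(p)}p\Big).
\end{equation}
Half of the primes split in $\mathcal O$, so the choice $f=r_*^{3/2}$ gives the first estimate.

Choose $q\ge3$ with $q\mathcal O\subset\LL$. Let $\cP$ be the set of split primes $p=\pi\bar\pi$ with $\pi\in\mathcal O$ and $\pi\equiv1\pmod q$, and put $\theta_p=|\arg\pi|$. By Hecke's theorem \cite{Hecke}, $\cP$ has positive density $\delta_0$ among the primes, and the $\theta_p$ are equidistributed in $[0,\pi]$.

Suppose that $p\in\cP$ exactly divides $n$. Every $\xi\in\LL$ of norm $n$ is divisible by exactly one of $\pi$ and $\bar\pi$. Replacing this factor by its conjugate preserves the norm and the class of $\xi$ modulo $q$, and so gives another point of $\LL$. If there are $\omega(n)$ such primes, we obtain a free action of $(\Z/2\Z)^{\omega(n)}$ on the points of norm $n$. The sum of $(\xi/|\xi|)^k$ over an orbit has modulus $\prod|2\cos k\theta_p|$. Hence, for $n\in S$,
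$$r(n)\ge2^{\omega(n)},\qquad|w_k(n)|\le r(n)\prod_{p\in\cP,\ p\|n}|\cos k\theta_p| .$$
For numbers $t_p\in[0,1]$, the bound \eqref{HR} gives
$$\sum_{n\le x}r_*(n)\prod_{p\in\cP,\ p\|n}t_p\ll x\exp\Big(-2\sum_{p\in\cP,\ p\le x}\frac{1-t_p}p\Big).$$
With $t_p=1/2$ the right side is $x(\log x)^{-\delta_0+o(1)}$. If $0<r(n)\le y$ then $y2^{-\omega(n)}\ge1$, so the second estimate holds with $c=\delta_0/3$. With $t_p=|\cos k\theta_p|$ the sum over $p$ diverges, by equidistribution, and the third estimate follows.\qed

\subsection{Additive quadruples}\label{quadruples}
We prove Lemma~\ref{free}. Suppose that $\xi_1+\dots+\xi_4=0$ in a window, without cancellation in pairs. Then $u_i=\xi_1+\xi_i$ is nonzero for $i=2,3,4$. We have
$$2\langle u_3,u_4\rangle=|\xi_1|^2+|\xi_2|^2-|\xi_3|^2-|\xi_4|^2,$$
and similarly for the other pairs. So $|\langle u_i,u_j\rangle|\le L^2$ for $i\ne j$.

Among three lines in the plane, two make an angle of at most $\pi/3$. For these two, $|u_i||u_j|\le2L^2$, and hence $|u_i|\ll L^2$. From $|\xi_i|^2=|\xi_1|^2-2\langle\xi_1,u_i\rangle+|u_i|^2$ we get $\langle\xi_1,u_i\rangle\ll L^4$. So $\xi_1$ lies in one of $O(L^4)$ fixed strips of width $O(L^4)$. Each of them contains $O(L^4\sqrt X)$ lattice points with $|\xi|^2\le3X$.\qed

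\subsection{Close pairs on Diophantine tori}\label{pairs}
The left side of \eqref{EMM} is at most the number of $(\xi,\eta)\in\LL^2$, in a ball of radius $O(\sqrt X)$, at which the form $|\xi|^2-|\eta|^2$ lies in $(-1,1)$. This form has signature $(2,2)$, and our Diophantine condition ensures that it is not ``extremely well approximable'' in the sense of Eskin, Margulis and Mozes. For such a form they prove \cite[Theorem 1.3]{EMM} that the number of integer points in a ball of radius $T$ with value in a fixed interval, excluding points on rational isotropic planes, is asymptotic to a constant times $T^2$. They also show that an irrational form has at most four such planes, and each plane contains $O(T^2)$ points. This gives \eqref{EMM}.

\end{document}
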